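\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\GL{\mathbb{GL}}\def\U{\mathbb U}\def\ii{\mathrm i}\def\eps{\varepsilon}
\def\HH{\mathcal H}\def\aa{\mathsf a}\def\pp{\mathfrak p}\def\bb{\mathfrak b}\def\gg{\mathfrak g}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\DeclareMathOperator{\sh}{sh}\DeclareMathOperator{\erfc}{erfc}

\begin{document}

\title{Edge Fluctuations of Brownian Motions on $\GL_N$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the microscopic behavior of the eigenvalues at the boundary of the spectrum for the two-parameter family of unitarily invariant Brownian motions on $\GL_N$. At every boundary point off the unit circle, the eigenvalues converge to the Ginibre edge process. The spectral radius has Gumbel fluctuations, with explicit centering and scale. At the critical time, when the spectrum closes up around the origin, the local scale at the point of contact is $N^{-1/4}$. All correlation measures converge there, to limits that do not depend on the parameters, and we compute the limiting density. The proofs rest on an exact formula that reduces the $k$-point function, for every $N$, to a $2k\times2k$ determinant of averaged ratios of characteristic polynomials of unitary Brownian motion.
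\end{abstract}

\tableofcontents

\section{Introduction}

We study how the extreme eigenvalues of Brownian motions on $\GL_N=\mathrm{GL}(N,\C)$ fluctuate when $N$ is large.

Fix $r,s>0$, and let $H_1,H_2$ be independent Hermitian Brownian motions whose entries have variance $t/N$. The \emph{$(r,s)$-Brownian motion} of Kemp \cite{Kemp} solves
\begin{equation}\label{e.sde}
dB=B\,dW-\tfrac12(r-s)B\,dt,\qquad W=\ii\sqrt r\,H_1+\sqrt s\,H_2,\qquad B(0)=I.
\end{equation}
The degenerate case $s=0$ is Brownian motion on the unitary group $\U_N$. Since $B_{r,s}(t)$ has the law of $B_{rt,st}(1)$, we take $t=1$. We write $z_1,\dots,z_N$ for the eigenvalues of $B=B_{r,s}(1)$, and set
\[ \sigma=r+s,\qquad u=r-s. \]
The standard Brownian motion on $\GL_N$ at time $t$ corresponds to $r=s=t/2$. The following is known as $N\to\infty$.
\begin{itemize}
\item The process converges in noncommutative distribution to a free multiplicative Brownian motion \cite{Biane,Cebron,Kemp}, and the convergence is strong \cite{BCC}.
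\item Trace polynomials in the process have Gaussian fluctuations. This is the theorem of C\'ebron and Kemp \cite{CK}, which extends the work of L\'evy and Ma\"ida \cite{LM} on $\U_N$.
\item The empirical eigenvalue distribution converges \cite{BCKP} to the Brown measure of the limit, which was computed in \cite{DHK,HH}.
\end{itemize}

These results are macroscopic. They do not say how the largest eigenvalue fluctuates, what the eigenvalues look like near the boundary, or what happens at $\sigma=4$, where the limiting support changes from a disk to an annulus.

For the Ginibre ensemble, the edge process is described in \cite{FH} and the extreme eigenvalues in \cite{Rider,Bender}. These limits have been proved universal for matrices with independent entries \cite{CES,CEX}, and the edge process also for their additive deformations \cite{CCEJ} and for random normal matrices \cite{HW}. Those proofs use independence of the entries or a determinantal structure, and neither is at hand for $B$. We answer the three questions by a different route.

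To describe the boundary, put $\sh\alpha=2\sinh(\alpha/2)$ and
\[ f_v(\alpha)=\alpha-\frac v2\coth\frac\alpha2,\qquad T(x+\ii\varphi)=\frac{2x(\cosh x-\cos\varphi)}{\sinh x}. \]
By \cite{DHK,HH}, the boundary points of the limiting support outside the unit circle are the points $e^{f_u(\alpha)}$ with $\Re\alpha>0$ and $T(\alpha)=\sigma$. Those inside are their images under $z\mapsto1/\bar z$. (Our proofs do not use this identification.) The law of the eigenvalues is invariant under $z\mapsto 1/\bar z$, so we state our results for the outer boundary only. The first is a simplified form of our main Theorem \ref{main}.

\begin{theorem}\label{t.edge}
Let $\Re\alpha>0$ and $T(\alpha)=\sigma$, and put $z_*=e^{f_u(\alpha)}$ and $\lambda=f_\sigma'(\alpha)/f_u'(\alpha)$. Then $\Re\lambda>0$, and the points
\[ \lambda\sqrt{\frac{N}{4s\Re\lambda}}\;\log\frac{z_j}{z_*},\qquad 1\le j\le N, \]
converge in distribution to the determinantal process on $\C$ with kernel
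\[ K(\zeta,\zeta')=\frac1{2\pi}\,e^{\zeta\bar\zeta'-|\zeta|^2/2-|\zeta'|^2/2}\erfc\Big(\frac{\zeta+\bar\zeta'}{\sqrt2}\Big). \]
All correlation functions converge locally uniformly.
\end{theorem}

For the spectral radius, let $x_0>0$ solve $2x_0\tanh(x_0/2)=\sigma$, let $Z=\sh(x_0)^2$, and set
\begin{gather*}
X_0=s\coth\frac{x_0}2,\qquad \varrho_N=\frac{N(Z+\sigma)}{4s(Z+u)},\qquad \mathfrak c=\frac{4sZ\sinh x_0}{(Z+u)^2(Z+\sigma)},\\
m_N=\tfrac12\big(\log(\varrho_N/\mathfrak c^2)-5\log\log N-\log(2\pi^4)\big).
\end{gather*}

\begin{theorem}\label{t.gumbel}
The points
\[ (\mathsf x_j,\mathsf y_j)=\Big(2\sqrt{m_N\varrho_N}\,(\log|z_j|-X_0)-m_N,\ \ \sqrt{2\mathfrak c}\,(m_N\varrho_N)^{1/4}\arg z_j\Big) \]
converge in distribution, on every half-plane $\{\mathsf x>\mathsf x_*\}$, to the Poisson process of intensity $(2\pi)^{-1/2}e^{-\mathsf x-\mathsf y^2/2}\,d\mathsf x\,d\mathsf y$. Moreover, for every $\mathsf x\in\R$,
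\[ \P\Big(\log\max_j|z_j|\le X_0+\frac{m_N+\mathsf x}{2\sqrt{m_N\varrho_N}}\Big)\longrightarrow\exp(-e^{-\mathsf x}). \]
\end{theorem}

When $\sigma=4$, the two ends of the spectrum meet at $-1$, and a different limit appears. It is described completely in Theorem \ref{t.crit.full}.

\begin{theorem}\label{t.crit}
Let $\sigma=4$. For every $k$, the $k$-th correlation measure of the points $s^{-1}(N/3)^{1/4}\log(-z_j)$ converges vaguely to a limit that does not depend on $(r,s)$. For $k=1$, the limit has density
\begin{equation}\label{e.critdens}
\frac{6v^2}{\pi}\erfc\Big(\frac{\xi^2-3v^2}{\sqrt2}\Big)+\frac{e^{-(\xi^2-3v^2)^2/2}}{\pi\sqrt{2\pi}}\qquad\text{at the point }\xi+\ii v.
\end{equation}
\end{theorem}

\begin{remark}
(1) For $\sigma\ge4$, Theorems \ref{t.edge} and \ref{t.crit} cover every boundary point. For $\sigma<4$, the boundary crosses the unit circle at two points, which we do not treat.

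(2) The scale $N^{-1/4}$ was found for additive deformations of the Ginibre ensemble by Liu and Zhang \cite{LZ}; see also \cite{CEJ}. We expect the limit in Theorem \ref{t.crit} to be one of theirs, but we do not prove this.
\end{remark}

The method has two ingredients. First, after a Gaussian smoothing in the angular variables, the $k$-point function is given exactly by shift operators applied to a $2k\times2k$ determinant. Second, a positivity property allows us to undo the smoothing using only local information. In the limit the determinant splits into two blocks, and Cauchy's identity produces the determinantal process.

Several ideas come from earlier work. Hall and Ho \cite{HH2} used heat operators to relate characteristic polynomials for different values of $(r,s)$. The determinant for ratios of characteristic polynomials is the Giambelli property of \cite{BOS,ASW}. Our contour is the periodic version of Biane's curve \cite{Biane2}.

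Section \ref{s.back} collects the background. Section \ref{s.edge} derives the exact formula, states the main theorem, and proves it. Sections \ref{s.radius} and \ref{s.crit} study the spectral radius and the critical point. Appendix \ref{app} computes the joint eigenvalue density from which we start.

\section{Background}\label{s.back}

Section \ref{s.density} records the law of the eigenvalues, Section \ref{s.curve} the geometry of the boundary, and Section \ref{s.ops} the operators that we use. Throughout, $\eps=\sigma/N$, $\ell=\log N$ and $P=\sh^N$. The constants $c,C>0$ do not depend on $N$ and may change from line to line. The symbol $\doteq$ denotes equality up to a sign that depends only on the sizes involved.

\subsection{The eigenvalue density}\label{s.density}

Write $z_j=e^{w_j}$ with $w_j=x_j+\ii\theta_j\in\C/2\pi\ii\Z$. Let $\rho_k$ be the $k$-point correlation function of the $w_j$ with respect to Lebesgue measure. For any number of variables, put $A(w)=\prod_{i<j}\sh(w_i-w_j)$. With $N$ variables, $A(w)=\det[e^{\varpi_iw_j}]$, where $\varpi=(\frac{N-1}2,\dots,\frac{1-N}2)$.

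Let $U=B_{\sigma,0}(1)$ be unitary Brownian motion at time $\sigma$. Its density with respect to Haar measure, evaluated at $\mathrm{diag}(e^{\ii\theta})$, is
\[ p(\theta)=\sum_\Lambda d_\Lambda e^{-\sigma c_\Lambda/2}\chi_\Lambda(e^{\ii\theta})=\sum_{m\in\Z^N}\hat p(m)e^{\ii m\cdot\theta},\qquad Nc_\Lambda=|\Lambda+\varpi|^2-|\varpi|^2. \]
Here $\Lambda$ runs over the highest weights, with dimensions $d_\Lambda$ and characters $\chi_\Lambda$. Every weight $m$ of $\Lambda$ satisfies $|m|^2\le Nc_\Lambda$. Hence
\[ q_v(\theta)=\sum_m\hat p(m)e^{v|m|^2/2N}e^{\ii m\cdot\theta} \]
is smooth for $0\le v<\sigma$. Let $\mathsf n(x)=(N/2\pi s)^{1/2}e^{-Nx^2/2s}$.

\begin{proposition}\label{p.density}
We have $q_v\ge0$ for $0\le v<\sigma$. The symmetric joint density of $w_1,\dots,w_N$ is
\[ \frac{e^{-2s|\varpi|^2/N}}{N!\,(2\pi)^N}\,|A(w)|^2\,q_s(\theta)\prod_j\mathsf n(x_j). \]
\end{proposition}

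This is a probabilistic form of Harish-Chandra's formula for principal series characters, and we prove it in Appendix \ref{app}. It shows that the law is invariant under $w\mapsto-\bar w$, as claimed in the introduction.

\subsection{The boundary curve}\label{s.curve}

Let $g$ be a local branch of $\log\sh$, so that $f_v(\alpha)=\alpha-vg'(\alpha)$. The product formula for $\sinh$ gives, with symmetric summation over $m\in\Z$,
\begin{equation}\label{e.g}
g'(\alpha)=\sum_m\frac1{\alpha-2\pi\ii m},\qquad\frac1{T(\alpha)}=\sum_m\frac1{|\alpha-2\pi\ii m|^2},\qquad \Re g'(\alpha)=\frac{\Re\alpha}{T(\alpha)}.
\end{equation}
The function $T(x+\ii\varphi)$ is strictly increasing in $x\ge0$ and in $\varphi\in[0,\pi]$, and $T(\ii\varphi)=4\sin^2(\varphi/2)$. Let $x(\varphi)=\inf\{x\ge0:T(x+\ii\varphi)\ge\sigma\}$. Let $\Gamma^+$ be the curve $\gamma(\varphi)=x(\varphi)+\ii\varphi$, $\varphi\in\R$, and let $\Gamma^-$ be its mirror image in $\ii\R$. Both curves are oriented upward, have finite length over a period, and stay away from $2\pi\ii\Z$.

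\begin{lemma}\label{l.curve}
The curve $\Gamma^+$ has a parametrization $\alpha(\theta)$, $\theta\in\R$, such that
\[ f_u(\alpha(\theta))=X(\theta)+\ii\theta=:e(\theta),\qquad f_\sigma(\alpha(\theta))=\ii\psi(\theta),\qquad X=\tfrac{2s}\sigma\Re\alpha, \]
with $\psi$ strictly increasing. It has the following properties.
\begin{enumerate}
\item $2sg'(\alpha(\theta))=X(\theta)+\ii(\theta-\psi(\theta))$.
\item If $X(\theta)>0$, then $\kappa=f_\sigma'(\alpha(\theta))$ and $\mu=f_u'(\alpha(\theta))$ are nonzero. Their ratio $\lambda=\kappa/\mu$ satisfies $\Re\lambda>0$, and $\psi'(\theta)=1/\Re(1/\lambda)$.
\item Put $I(\theta)=\log|\sh\alpha(\theta)|-\frac\sigma2\Re\big(g'(\alpha(\theta))^2\big)$. On $\Gamma^+$, the function $\Re[(\gamma-\ii\psi(\theta))^2/2\sigma-g(\gamma)]$ has its strict maximum $-I(\theta)$ at $\alpha(\theta)$. It lies below this maximum by at least $c|\gamma-\alpha(\theta)|^2$ when $|\gamma-\alpha(\theta)|\ge C$, uniformly in $\theta$. If $X(\theta)>0$, this holds for all $\gamma\in\Gamma^+$, with $c$ depending on $\theta$.
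\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e.g}, $f_\sigma(\gamma(\varphi))=\ii\vartheta(\varphi)$ with $\vartheta$ real, and $\vartheta(\varphi)-\varphi$ is periodic. Where $x(\varphi)>0$, we have $|g''|=|\sum_m(\gamma-2\pi\ii m)^{-2}|<1/\sigma$. Hence $|\kappa-1|<1$, $|\mu-1|<1$ and $\Re(1/\kappa)>\frac12$. The identity $\kappa\gamma'=\ii\vartheta'$ then gives $\vartheta'=1/\Re(1/\kappa)\in(0,2)$. Where $T(\ii\varphi)>\sigma$, we have $\vartheta'=1-\sigma/T\in(0,1)$.

Since $f_u=\frac{2s}\sigma\mathrm{id}+\frac u\sigma f_\sigma$, the function $\theta=\Im f_u(\gamma(\varphi))$ has derivative at least $2\min(r,s)/\sigma$ almost everywhere. This gives the parametrization. Item 1 follows from $f_u-f_\sigma=2sg'$. For item 2, note that $1/\lambda=u/\sigma+2s/(\sigma\kappa)$ has real part greater than $r/\sigma$, and that $\lambda(X'+\ii)=\ii\psi'$. Finally, the function in item 3 has $\varphi$-derivative $-(\vartheta(\varphi)-\psi(\theta))/\sigma$.
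\end{proof}

\begin{lemma}\label{l.tangent}
For $\alpha\notin2\pi\ii\Z$ and $h\in\C$,
\[ \log\Big|\frac{\sh(\alpha+h)}{\sh\alpha}\Big|=\Re(hg'(\alpha))+\frac{|h|^2}{2T(\alpha)}-D_\alpha(h),\qquad\text{where } D_\alpha\ge0. \]
For $\Re h\ge0$ we have $D_\alpha(h)\ge c|h|^2$, uniformly in each of two cases: when $\alpha$ lies in a compact subset of $\{\Re\alpha>0\}$; and when $\alpha\in\Gamma^+$ and $|h|$ is bounded below. Also $D_{\ii\pi}(h)\ge c\min(|h|^4,|h|^2)$ for all $h$.
\end{lemma}

\begin{proof}
Put $t_m=|\alpha+h-2\pi\ii m|^2/|\alpha-2\pi\ii m|^2-1$. The product formula gives the identity, with $D_\alpha(h)=\frac12\sum_m(t_m-\log(1+t_m))$. This vanishes only for $h=0$ and $h=-2\Re\alpha$. The identity itself shows that $D_\alpha(h)\sim|h|^2/2T(\alpha)$ as $h\to\infty$. If $\Re\alpha\ne0$, then $t_0$ and $t_1$ have independent differentials at $h=0$. If $\alpha=\ii\pi$, then $t_0+t_1=2|h|^2/\pi^2$. Compactness gives the rest.
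\end{proof}

\subsection{Heat and shift operators}\label{s.ops}

An \emph{exponential polynomial} is a linear combination of functions $e^{mw}$ with $m\in\frac12\Z$. For $v\in\R$, define $\HH_ve^{mw}=e^{vm^2/2N}e^{mw}$. Let $\Xi$ be $\sqrt{u/N}$ times a standard Gaussian variable; it is imaginary if $u<0$. Checking on exponentials, we see that for every $\beta\in\C$,
\begin{equation}\label{e.tilt}
\HH_uF(w)=e^{-Nu\beta^2/2}\,\E\big[e^{-N\beta\Xi}F(w+u\beta+\Xi)\big].
\end{equation}

The operator $\HH_{-2s}$ turns multiplication by $e^{nw}$ into a shift:
\[ \HH_{-2s}(e^{n\,\cdot}F)=S^n\HH_{-2s}F,\qquad S^nF(w)=e^{nw-sn^2/N}F(w-2sn/N). \]
We write $S^n=e^{n\aa}$. For example, $\sh(\aa-b)=e^{-b/2}S^{1/2}-e^{b/2}S^{-1/2}$. The weighted modulus $[F](w)=e^{-N(\Re w)^2/4s}|F(w)|$ satisfies
\begin{equation}\label{e.weight}
[S^nF](w)=[F](w-2sn/N).
\end{equation}

On exponential polynomials in $\omega_1,\dots,\omega_{2k}$, let $S_i^n=e^{n\aa_i}$ act on $\omega_i$, and define
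\[ L_{ij}=\sum_{n=\frac12,\frac32,\dots}S_i^{-n}S_{k+j}^{n},\qquad1\le i,j\le k. \]
Because of the factors $e^{-sn^2/N}$, all products of these series converge absolutely. Therefore identities between rational functions of the $e^{\aa_i/2}$ remain valid when $1/\sh(\aa_i-\aa_{k+j})$ is read as $L_{ij}$. In particular $L_{ij}$ inverts $\sh(\aa_i-\aa_{k+j})$, and Cauchy's identity becomes
\begin{equation}\label{e.cauchy}
A(\aa_1,\dots,\aa_k)\,A(\aa_{k+1},\dots,\aa_{2k})\prod_{i,j}L_{ij}\doteq\det[L_{ij}].
\end{equation}

\section{Edge Fluctuations}\label{s.edge}

Section \ref{s.exact} gives the exact formula for $\rho_k$, and Section \ref{s.main} states the main theorem. Section \ref{s.entries} estimates the entries of the determinant, and Section \ref{s.proof} completes the proof.

\subsection{An exact formula for the correlation functions}\label{s.exact}

For $0\le v<\sigma$, let $q_{v,s}$ be obtained from $p$ by using the multiplier of $q_v$ in the first $k$ angles and that of $q_s$ in the others. It is a Gaussian average of $q_{\max(v,s)}$, so it is nonnegative. For $\vartheta\in\R^k$ and $w\in\C^k$, define
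\[ G_v(\vartheta;w)=\frac{e^{-2s|\varpi|^2/N}}{(N-k)!\,(2\pi)^N}\int|A(w,w')|^2\,q_{v,s}(\vartheta,\theta')\prod_l\mathsf n(x'_l)\,dw', \]
where the integral is over the $N-k$ points $w'_l=x'_l+\ii\theta'_l$ of the cylinder. By Proposition \ref{p.density},
\begin{equation}\label{e.rhoG}
\rho_k(w)=G_s(\theta;w)\prod_{j\le k}\mathsf n(x_j).
\end{equation}

\begin{lemma}\label{l.inv}
The function $G_0(\cdot\,;w)$ is entire, and $|G_0(\vartheta+\ii y;w)|\le e^{N|y|^2/2\sigma}G_0(\vartheta;w)$ for $\vartheta,y\in\R^k$. For every $\vartheta\in\R^k$,
\begin{equation}\label{e.inv}
G_s(\theta;w)=\Big(\frac N{2\pi s}\Big)^{k/2}\int_{\R^k}\exp\Big(\frac N{2s}\sum_j(\vartheta_j+\ii y_j-\theta_j)^2\Big)G_0(\vartheta+\ii y;w)\,dy.
\end{equation}
\end{lemma}

\begin{proof}
The function $G_0$ is the convolution of $G_v\ge0$ with the Gaussian of covariance $(v/N)I$. This gives the bound with $v$ in place of $\sigma$, and we let $v\uparrow\sigma$. Formula \eqref{e.inv} holds on each Fourier mode, and the Fourier series may be integrated term by term because $s<\sigma$.
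\end{proof}

Since $s<\sigma$, the integrand of \eqref{e.inv} has Gaussian decay in $y$. So we will need $G_0$ only near a saddle point.

Let $e^{\ii\varphi_1},\dots,e^{\ii\varphi_N}$ be the eigenvalues of $U$. For $\Re b\ne0$, put
\[ \Phi(\omega,b)=\E\prod_l\frac{\sh(\omega-\ii\varphi_l)}{\sh(b-\ii\varphi_l)}. \]
Define also
\begin{gather*}
R(\alpha,\gamma)=\frac1{\sh(\alpha-\gamma)}\Big(e^{(\alpha-\gamma)/2}\frac{P(\alpha-\eps/2)}{P(\gamma-\eps/2)}-e^{-(\alpha-\gamma)/2}\frac{P(\alpha+\eps/2)}{P(\gamma+\eps/2)}\Big),\\
\Phi_0^\pm(\alpha,b)=\int_{\pm\sigma+\ii\R}R(\alpha,\gamma)\,e^{(\gamma-b)^2/2\eps}\,\frac{d\gamma}{\ii\sqrt{2\pi\eps}},\qquad F^\pm(\cdot,b)=\HH_u\Phi_0^\pm(\cdot,b).
\end{gather*}
The bracket in $R$ vanishes when $\sh(\alpha-\gamma)=0$. Hence these are exponential polynomials in the first variable, and $\Phi_0^\pm$ and $F^\pm$ are entire in $b$. Since $R$ is even and has real coefficients,
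\begin{equation}\label{e.sym}
F^\mp(-\bar w,-\bar b)=\overline{F^\pm(w,b)}.
\end{equation}

\begin{lemma}\label{l.ratio}
If $\pm\Re b>0$, then $\Phi(\cdot,b)=\HH_\sigma\Phi_0^\pm(\cdot,b)$. For $\omega_1,\dots,\omega_n\in\C$ and $b_1,\dots,b_n\notin\ii\R$,
\begin{equation}\label{e.giambelli}
\det\Big[\frac1{\sh(\omega_i-b_j)}\Big]\,\E\prod_{i,l}\frac{\sh(\omega_i-\ii\varphi_l)}{\sh(b_i-\ii\varphi_l)}=\det\Big[\frac{\Phi(\omega_i,b_j)}{\sh(\omega_i-b_j)}\Big].
\end{equation}
\end{lemma}

\begin{proof}
By symmetry and analyticity, it suffices to prove the first claim for $\Re b$ large and positive. The generating function of the hook Schur functions gives
\[ \prod_l\frac{\sh(\omega-\ii\varphi_l)}{\sh(b-\ii\varphi_l)}=e^{N(\omega-b)/2}+\sh(\omega-b)\sum_{i\ge0,\ 0\le j<N}(-1)^js_{(i|j)}(U)\,e^{m\omega-m'b}, \]
where $m=\frac{N-1}2-j$ and $m'=\frac{N+1}2+i$. We have $\E s_{(i|j)}(U)=s_{(i|j)}(I)e^{\eps(m^2-m'^2)/2}$. Let $\mathcal T$ act as $\HH_\sigma$ in $\omega$ and as $\HH_{-\sigma}$ in $b$. Then
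\[ \Phi=e^{N(\omega-b)/2}+\sh(\omega-b)\,\mathcal T\,\frac{P(\omega)/P(b)-e^{N(\omega-b)/2}}{\sh(\omega-b)}. \]
Moving a factor $e^{\pm(\omega-b)/2}$ inside $\mathcal T$ shifts both variables by $\mp\eps/2$, and $\mathcal T$ fixes $e^{N(\omega-b)/2}$. Thus $\Phi=\mathcal TR$. The operator $\HH_{-\sigma}$ is the Gaussian integral along a vertical line, so the first claim follows.

For \eqref{e.giambelli}, Weyl's character and dimension formulas show that $p(\varphi)A(\ii\varphi)$ is a determinant of functions of the individual $\varphi_l$. So the density of the angles is $A(\ii\varphi)$ times such a determinant. Consider the matrix with rows indexed by $v\in(\omega,\ii\varphi)$, and with the columns $e^{\varpi_1v},\dots,e^{\varpi_Nv}$ and $e^{N(v-b_j)/2}/\sh(v-b_j)$ for $j\le n$. By the Cauchy--Vandermonde identity, its determinant is, up to sign, $A(\ii\varphi)$ times the quantity averaged on the left of \eqref{e.giambelli}. Integrate by Andr\'eief's formula, and take the Schur complement of the $N\times N$ block. The result is an $n\times n$ determinant whose $(i,j)$ entry depends only on $(\omega_i,b_j)$. The case $n=1$ identifies this entry.
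\end{proof}

\begin{proposition}\label{p.exact}
Let $\vartheta\in\C^k$ with $A(\ii\vartheta)\ne0$. Let $\mathcal D(\omega_1,\dots,\omega_{2k})$ be the $2k\times2k$ determinant whose entry in row $i$ and column $(j,\pm)$ is
\[ \Big(\prod_{l\ne j}\sh(\aa-\ii\vartheta_l)\,F^\pm(\cdot,\ii\vartheta_j)\Big)(\omega_i). \]
Then
\begin{equation}\label{e.exact}
G_0(\vartheta;w)\doteq\frac1{(2\pi)^kA(\ii\vartheta)^2}\Big(\prod_{i,j\le k}L_{ij}\,\mathcal D\Big)(w,-\bar w).
\end{equation}
\end{proposition}

\begin{proof}
By analyticity we may take $\vartheta$ real. Expand $A$ and $\bar A$ into exponentials in the definition of $G_0$. For a mode $e^{mw'_l+m'\bar w'_l}$, the integral in $x'_l$ and the multiplier of $q_{0,s}$ together contribute $e^{s(m^2+m'^2)/N}$. In each term of $A$, the squares of all $N$ exponents add up to $|\varpi|^2$. Hence $G_0(\vartheta;w)\doteq(\HH_{-2s}^{\otimes2k}\mathcal Q)(w,-\bar w)$, where
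\[ \mathcal Q(\omega)=\frac1{(N-k)!\,(2\pi)^N}\int p(\vartheta,\varphi)\,A(\omega_1,\dots,\omega_k,\ii\varphi)\,A(\omega_{k+1},\dots,\omega_{2k},\ii\varphi)\,d\varphi \]
and the integral is over $N-k$ angles.

Apply \eqref{e.giambelli} with $n=2k$ and the points $b=\ii\vartheta_j\pm\eta$, and let $\eta\downarrow0$. The Cauchy determinant is asymptotic, up to sign, to
\[ (2\eta)^kA(\omega)A(\ii\vartheta)^4\prod_{i,j}\sh(\omega_i-\ii\vartheta_j)^{-2}. \]
The $N$ angles have density $p\,|A(\ii\varphi)|^2/(N!(2\pi)^N)$. By partial fractions, $A(\ii\varphi)/\prod_{j,l}\sh(\eta+\ii\vartheta_j-\ii\varphi_l)$ is a sum, over injections $j\mapsto l_j$, of smooth multiples of $\prod_j\sh(\eta+\ii\vartheta_j-\ii\varphi_{l_j})^{-1}$. In $\eta^k$ times its squared modulus, the cross terms tend to zero in $L^1$. Also $\eta|\sh(\eta+\ii t)|^{-2}\to\pi\delta_0(t)$ on the circle. So in the limit exactly one angle is pinned at each $\vartheta_j$, and $\eta^k$ times the expectation in \eqref{e.giambelli} tends, up to sign, to
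\[ \frac{\pi^k\prod_{i,j}\sh(\omega_i-\ii\vartheta_j)}{A(\ii\vartheta)^2}\cdot\frac{\mathcal Q(\omega)}{A(\omega_1,\dots,\omega_k)A(\omega_{k+1},\dots,\omega_{2k})}. \]
Combining the last two displays gives
\[ (2\pi)^kA(\ii\vartheta)^2\prod_{i,j\le k}\sh(\omega_i-\omega_{k+j})\,\mathcal Q(\omega)\doteq\det\Big[\prod_{l\ne j}\sh(\omega_i-\ii\vartheta_l)\,\HH_\sigma\Phi_0^\pm(\omega_i,\ii\vartheta_j)\Big]. \]
Now apply $\HH_{-2s}$ in every variable, use $\sigma-2s=u$, and apply $\prod L_{ij}$.
\end{proof}

\subsection{Main theorem}\label{s.main}

Fix $\theta_*$ with $X(\theta_*)>0$. Let $\kappa,\mu,\lambda$ be the values given by Lemma \ref{l.curve} at $\alpha_*=\alpha(\theta_*)$. Near $e(\theta_*)$, define $a=f_\sigma\circ f_u^{-1}$ using the local inverse. Then $a(e(\theta))=\ii\psi(\theta)$ and $a'(e(\theta_*))=\lambda$. Put
\[ \varrho=\frac{N|\lambda|^2}{4s\Re\lambda},\qquad\Psi(z)=\frac1{\pi\sqrt{2\pi}}\int_0^\infty e^{-\nu z-\nu^2/2}\,d\nu=\frac{e^{z^2/2}}{2\pi}\erfc\frac z{\sqrt2}. \]

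\begin{theorem}\label{main}
Fix $k$ and $M$. Let $w_j=e(\theta_j)+\delta_j$ for $j\le k$, with
\[ |\theta_j-\theta_*|\le N^{-1/5},\qquad-M/\sqrt N\le\delta_j\le\ell/\sqrt N. \]
Put $\zeta_j=(N/4s\Re\lambda)^{1/2}\big(a(w_j)-\ii\psi(\theta_*)\big)$. Then, uniformly,
\[ \rho_k(w)=\varrho^k\prod_je^{-2(\Re\zeta_j)^2}\Big(\det\big[\Psi(\zeta_i+\bar\zeta_j)\big]+O(N^{-1/6})\Big). \]
\end{theorem}

This implies Theorem \ref{t.edge}. Indeed, on the scale $N^{-1/2}$ we may replace $a$ by its linearization, and $\varrho$ is the Jacobian of the rescaling. Moreover $K(\zeta,\zeta')=e^{-\zeta\Re\zeta}\,\Psi(\zeta+\bar\zeta')\,e^{-\bar\zeta'\Re\zeta'}$. The limit process is determined by its correlation functions, so convergence in distribution follows.

Farther from the boundary we use the following bound.

\begin{proposition}\label{p.decay}
We have $\rho_1(e(\theta)+\delta)\le CN^Ce^{-cN\delta^2}$, uniformly in each of two cases:
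\begin{itemize}
\item[(a)] $\delta\ge0$, and $\theta$ lies in a compact subset of $\{X>0\}$;
\item[(b)] $\delta\ge\delta_0$ for a fixed $\delta_0>0$, and $\theta\in\R$.
\end{itemize}
\end{proposition}

\subsection{Estimates for the entries}\label{s.entries}

For large $N$, the contours defining $\Phi_0^\pm$ can be moved to $\Gamma^\pm$, since the poles of $R$ are at $\gamma\in\pm\eps/2+2\pi\ii\Z$. Put $P^*(\alpha)=\max_{|h|\le4\eps}|P(\alpha+h)|$. When $\gamma$ stays away from $2\pi\ii\Z$,
\begin{equation}\label{e.R}
|R(\alpha,\gamma)P(\gamma)|\le CNP^*(\alpha).
\end{equation}
This is immediate if $\alpha-\gamma$ is at distance at least $\eps$ from $2\pi\ii\Z$. Otherwise it follows from the maximum principle in $\alpha$.

\begin{lemma}\label{l.global}
Let $F$ be an exponential polynomial with $|F|\le P^*$. In cases (a) and (b) of Proposition \ref{p.decay},
\[ [\HH_uF](e(\theta)+\delta)\le C\exp\Big(NI(\theta)-\frac{N(\theta-\psi(\theta))^2}{4s}-cN\delta^2\Big). \]
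\end{lemma}

\begin{proof}
Let $\alpha=\alpha(\theta)$, $w=e(\theta)+\delta$ and $d=\sigma\delta/2s$. Use \eqref{e.tilt} with $\beta=g'(\alpha)+\delta/2s$, so that $w+u\beta=\alpha+d$. Apply Lemma \ref{l.tangent} with $h=d+\Xi$, recalling that $T(\alpha)\ge\sigma$. By Lemma \ref{l.curve}(1), the terms in $\delta$, $\delta^2$, $\Xi$ and $\delta\Xi$ cancel, and we obtain
\begin{multline*}
e^{-N(\Re w)^2/4s}\big|e^{-Nu\beta^2/2-N\beta\Xi}P(\alpha+d+\Xi)\big|\\
\le\exp N\Big(I(\theta)-\frac{(\theta-\psi(\theta))^2}{4s}+\frac{|\Xi|^2}{2\sigma}-D_\alpha(d+\Xi)\Big).
\end{multline*}
Replacing $P$ by $P^*$ costs a factor $e^{C(1+d+|\Xi|)}$ and moves the argument of $D_\alpha$ by $O(\eps)$. Since $|u|<\sigma$, the density of $\Xi$ absorbs $e^{N|\Xi|^2/2\sigma}$ and leaves a factor $e^{-cN|\Xi|^2}$. This gives the required decay on the event $|\Xi|\ge d/2$. On its complement $D_\alpha\ge cd^2$, except when $d=O(\eps)$, in which case no decay is claimed.
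\end{proof}

\begin{proof}[Proof of Proposition \ref{p.decay}]
By \eqref{e.R} and Lemma \ref{l.curve}(3),
\[ |\Phi_0^\pm(\cdot,\ii\psi(\theta))|\le CN^{3/2}e^{-NI(\theta)}P^*. \]
Lemma \ref{l.inv} with $\vartheta=\psi(\theta)$ gives $G_s(\theta;w)\le Ce^{N(\theta-\psi(\theta))^2/2s}G_0(\psi(\theta);w)$. Insert \eqref{e.exact} with $k=1$ into this, and use \eqref{e.rhoG}, \eqref{e.weight}, \eqref{e.sym} and Lemma \ref{l.global}. The exponentials that depend only on $\theta$ cancel. What remains is $\rho_1(w)\le CN^C\sum_ne^{-cN(\delta+2sn/N)^2}$, which gives the claim.
\end{proof}

For $v\in\{u,\sigma\}$, define $g_v$ near $f_v(\alpha_*)$ by $g_v(f_v(\alpha))=g(\alpha)-vg'(\alpha)^2/2$. Then $g_v'(f_v(\alpha))=g'(\alpha)$, so that $a(w)=w-2sg_u'(w)$. Set
\[ \pp=e^{Ng_u},\qquad\bb^+=e^{-Ng_\sigma},\qquad\bb^-(b)=\overline{\bb^+(-\bar b)},\qquad P_u=\HH_uP. \]

\begin{lemma}\label{l.local}
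Uniformly for $|w-e(\theta_*)|+|b-\ii\psi(\theta_*)|\le CN^{-1/5}$,
\begin{align*}
P_u(w)&=\pp(w)\big(\mu^{-1/2}+O(N^{-1/5})\big),\\
F^+(w,b)&=\bb^+(b)\big(\kappa^{1/2}P_u(w)+O(N^{-1/5})\pp(w)\big),\\
F^-(w,b)&=O(N^{-1/5})\,\bb^-(b)\pp(w).
\end{align*}
Moreover $|\Phi_0^\pm(\alpha,b)|\le CN^{3/2}|\bb^\pm(b)|P^*(\alpha)$ for all $\alpha\in\C$.
\end{lemma}

\begin{proof}
Let $\alpha_w=f_u^{-1}(w)$, and use \eqref{e.tilt} with $\beta=g'(\alpha_w)$. By Lemma \ref{l.tangent},
\[ |e^{-N\beta\Xi}P(\alpha_w+\Xi)|\le|P(\alpha_w)|\,e^{N|\Xi|^2/2T(\alpha_w)}, \]
and $T(\alpha_w)$ is close to $\sigma>|u|$. So Laplace's method applies at $\Xi=0$. It gives the factor $(1-ug''(\alpha_w))^{-1/2}$, which proves the first estimate.

The phase $(\gamma-b)^2/2\sigma-g(\gamma)$ has a critical point at $\gamma_b=f_\sigma^{-1}(b)$. Its value there is $-g_\sigma(b)$, and its second derivative is $f_\sigma'(\gamma_b)/\sigma$. Translate $\Gamma^+$ by $\gamma_b-\alpha_*$. The quadratic drop in Lemma \ref{l.curve}(3) persists on the translated contour: near $\gamma_b$ by $C^2$-closeness, and elsewhere because the phase changes by $O(N^{-1/5}(1+|\gamma|))$. We treat $\Gamma^-$ by reflection. Together with \eqref{e.R}, this proves the last claim.

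It also localizes the joint integral in $(\Xi,\gamma)$ that defines $F^\pm$ near the critical points. There, $P(\alpha\mp\eps/2)/P(\alpha)=e^{\mp\sigma g'(\alpha)/2+O(1/N)}$, and likewise for $\gamma$. Using the maximum principle near $\alpha=\gamma$, we get
\[ R(\alpha,\gamma)\frac{P(\gamma)}{P(\alpha)}=\frac{\sh(f_\sigma(\alpha)-f_\sigma(\gamma))}{\sh(\alpha-\gamma)}+O(1/N). \]
At the critical point for $F^+$, this amplitude is $\kappa+O(N^{-1/5})$, and the Gaussian integral in $\gamma$ contributes $\kappa^{-1/2}$. At the critical point for $F^-$, we have $\gamma$ near $-\bar\alpha_*$. Then the numerator is $O(N^{-1/5})$, while the denominator is close to $\sh(2\Re\alpha_*)\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{s.proof}

Order the points so that $\theta_1\le\dots\le\theta_k$. Put $\psi_j=\psi(\theta_j)$ and $d_{ij}=N^{-1/2}+|\theta_i-\theta_j|$. We evaluate \eqref{e.exact} at
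\[ \vartheta_j=\psi_j+j/\sqrt N+\ii y_j,\qquad|y_j|\le\ell/\sqrt N. \]
Since $\psi'(\theta_*)>0$, this choice gives $|A(\ii\vartheta)|^2\ge c\prod_{i<j}d_{ij}^2$. Write
\[ \mathcal N=\prod_j\bb^+(\ii\vartheta_j)\bb^-(\ii\vartheta_j)|\pp(w_j)|^2. \]
Steps 1 to 3 find the asymptotics of $G_0(\vartheta;w)/\mathcal N$, and Step 4 inserts them in \eqref{e.inv}.

\paragraph{Step 1: the size of the operators.}
For the variables $\omega_{k+j}$, replace $\pp(\omega)$ by $\overline{\pp(-\bar\omega)}$, and put $\theta_{k+j}=\theta_j$. We measure a holomorphic function $F(\omega)$ by the supremum of $|F/\prod_i\pp(\omega_i)|$ on a polydisk centered at $(w,-\bar w)$, of radius between $2\ell^2/\sqrt N$ and $3\ell^2/\sqrt N$. The radius shrinks by $N^{-1/2}$ each time an operator is applied.

For bounded $n$, in one variable,
\[ (S^nF/\pp)(\omega)=e^{na(\omega)}(1+O(1/N))\,(F/\pp)(\omega-2sn/N). \]
By Cauchy's estimate, it follows that $S_i^n=e^{\ii n\psi(\theta_i)}+O(\ell^2/\sqrt N)$ in our norm. Hence:
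\begin{itemize}
\item $\sh(\aa_i-\ii\vartheta_l)$ and $\sh(\aa_{k+i}-\ii\vartheta_l)$ have norm $O(\ell^2d_{il})$;
\item $\sh(\aa_i-\aa_{k+j})=\eta_{ij}+\mathcal E_{ij}$, where $\eta_{ij}=\sh(\ii\psi_i-\ii\psi_j)$ and $\mathcal E_{ij}$ has norm $O(\ell^2/\sqrt N)$.
\end{itemize}
When $|\theta_i-\theta_j|\ge N^{-1/2}$, we have $|\eta_{ij}|\ge cd_{ij}$, and we rewrite $L_{ij}$ as $\eta_{ij}^{-1}(1-L_{ij}\mathcal E_{ij})$. All these operators commute, so we may apply the infinite sums last.

We truncate each infinite sum at $n\le\sqr N\ell^2/2sk$. In an omitted term, some variable is shifted outward by at least $\ell^2/k\sqrt N$. Use \eqref{e.weight}, Lemma \ref{l.global} and the last claim of Lemma \ref{l.local} for such variables, and the local estimates for the others. The omitted terms then add up to at most $|\mathcal N|e^{C\ell^2-c\ell^4}$, which is negligible.

For the remaining terms, Taylor's formula gives
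\begin{equation}\label{e.ladder}
S^{-n}\pp(w_j)=\pp(w_j)\exp\big(-na(w_j)-s\lambda n^2/N+O(N^{-1/5}\ell^4)\big)
\end{equation}
for $0\le n\le\sqrt N\ell^2/2s$. Since $\Re a(w_j)\ge-C/\sqrt N$ and $\Re\lambda>0$, this is $O(|\pp(w_j)|)$. Each truncated sum therefore costs a factor $O(\sqrt N\ell^2)$. In all cases, $L_{ij}$ costs $O(\ell^C/d_{ij})$.

\paragraph{Step 2: the determinant splits.}
Use Lemma \ref{l.local} and \eqref{e.sym} to separate each $F^\pm(\omega_i,\ii\vartheta_j)$ into a main part and an error. The main part is $\kappa^{1/2}\bb^+P_u$ for $i\le k$ and the sign $+$. It is $(-1)^N\overline{\kappa^{1/2}}\,\bb^-P_u$ for $i>k$ and the sign $-$. Otherwise it is zero. Each error has norm $O(N^{-1/5}|\bb^\pm|)$.

Since $d_{ij}\ge d_{ii}$, we have $\prod_{l\ne j}d_{il}\le\prod_{l\ne i}d_{il}$. So any term in the expansion of $\mathcal D$ that contains an error contributes to \eqref{e.exact} at most
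\[ |\mathcal N|\,N^{-1/5}\ell^C\cdot\prod_{i<j}d_{ij}^4\cdot\prod_{i,j}d_{ij}^{-1}\cdot\prod_{i<j}d_{ij}^{-2}=|\mathcal N|\,N^{k/2-1/5}\ell^C. \]
The three products come from the rows, from the $L_{ij}$, and from $A(\ii\vartheta)^{-2}$.

\paragraph{Step 3: the main term.}
The main parts form a block diagonal matrix. By Cauchy's identity,
\[ \det\Big[\prod_{l\ne j}\sh(\aa_i-\ii\vartheta_l)\Big]_{i,j\le k}\doteq A(\aa_1,\dots,\aa_k)A(\ii\vartheta), \]
and likewise for the second block. The factor $A(\ii\vartheta)^2$ cancels. By \eqref{e.cauchy}, the contribution to \eqref{e.exact} is, up to sign,
\[ \Big(\frac{|\kappa|}{2\pi}\Big)^k\prod_j\bb^+(\ii\vartheta_j)\bb^-(\ii\vartheta_j)\cdot\det\Big[\sum_{n=\frac12,\frac32,\dots}S^{-n}P_u(w_i)\,\overline{S^{-n}P_u(w_j)}\Big]. \]
Insert Lemma \ref{l.local} and \eqref{e.ladder}, and put $\nu=n(4s\Re\lambda/N)^{1/2}$. The $(i,j)$ entry becomes a Riemann sum for $\Psi(\zeta_i+\bar\zeta_j)$. Its mesh is $O(N^{-1/2})$, and the integrand has total variation $O(N^{3/10})$. Therefore
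\begin{equation}\label{e.G0}
G_0(\vartheta;w)\doteq\mathcal N\Big(\frac{|\lambda|}{2\pi}\cdot\pi\sqrt{2\pi}\cdot\sqrt{\frac N{4s\Re\lambda}}\Big)^k\Big(\det[\Psi(\zeta_i+\bar\zeta_j)]+O(N^{-1/5}\ell^C)\Big).
\end{equation}
The determinant is nonnegative and bounded.

\paragraph{Step 4: undoing the smoothing.}
Write $\bb^+(\ii\vartheta)\bb^-(\ii\vartheta)=e^{-NV(\vartheta)}$, with $V$ holomorphic. By Lemma \ref{l.curve}(1),
\[ V(\psi(\theta))=2I(\theta),\qquad V'(\psi(\theta))=(\psi(\theta)-\theta)/s. \]
So $(\vartheta-\theta_j)^2/2s-V(\vartheta)$ has a critical point at $\psi_j$. Differentiating the second identity shows that its second derivative there is $1/(s\psi'(\theta_j))=\Re(1/\lambda)/s+O(N^{-1/5})$.

Use \eqref{e.inv} with real parts $\psi_j+j/\sqrt N$. By Lemma \ref{l.inv} and \eqref{e.G0} at $y=0$, the region $\max_j|y_j|>\ell/\sqrt N$ gives a relative error $O(e^{-c\ell^2})$. On the rest, each Gaussian integral gives $\Re(1/\lambda)^{-1/2}(1+O(N^{-1/5}\ell^C))$. The integral of its modulus is bounded, so the error in \eqref{e.G0} is not amplified. The constant for each point is
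\[ \sqrt{\frac N{2\pi s}}\cdot\frac{|\lambda|}{\sqrt{\Re\lambda}}\cdot\frac{|\lambda|}{2\pi}\cdot\pi\sqrt{2\pi}\cdot\sqrt{\frac N{4s\Re\lambda}}=\varrho. \]
Since $\rho_k\ge0$, we may take moduli to remove the sign. We obtain
\[ \rho_k(w)=\varrho^k\prod_je^{NE(w_j)}\Big(\det[\Psi(\zeta_i+\bar\zeta_j)]+O(N^{-1/6})\Big), \]
where
\[ E(x+\ii\theta)=-\frac{x^2}{2s}+\frac{(\psi(\theta)-\theta)^2}{2s}-2I(\theta)+2\Re g_u(x+\ii\theta). \]
Lemma \ref{l.curve}(1) gives $E(e(\theta))=0$. Also $\partial_xE=-\Re a/s$, and $\Re a(e(\theta)+\delta)=\delta\Re\lambda\,(1+O(N^{-1/5}))$. Hence $NE(w_j)=-2(\Re\zeta_j)^2+O(N^{-1/5}\ell^2)$, which completes the proof of Theorem \ref{main}. \hfill$\square$

\section{Study of the spectral radius}\label{s.radius}

The extreme eigenvalues lie about $\sqrt{\ell/N}$ outside the boundary, in an arc of length about $N^{-1/4}$. Theorem \ref{main} covers this region, and Proposition \ref{p.decay} covers the rest.

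\begin{proof}[Proof of Theorem \ref{t.gumbel}]
Take $\theta_*=0$. Since $T(x)=2x\tanh(x/2)$ for real $x$, we have $\alpha_*=x_0$ and $X(0)=X_0$. Since $f_v'=1+v/\sh^2$, we have $\lambda=(Z+\sigma)/(Z+u)$ and $\varrho=\varrho_N$.

The function $X$ is even, and $\Re a(X(\theta)+\ii\theta)=0$. Differentiating twice gives $X''(0)=a''(X_0)/\lambda=-\mathfrak c$. By the monotonicity of $T$, the function $X$ has no other maximum. Thus
\[ X(\theta)=X_0-\mathfrak c\,\theta^2/2+O(\theta^4),\qquad X(\theta)\le X_0-c\theta^2\quad\text{for }|\theta|\le\pi. \]

Consider points $w=e(\theta)+\delta$ with $\mathsf x>\mathsf x_*$. For large $N$ they satisfy $\delta\ge c\theta^2$. By Proposition \ref{p.decay}, the expected number of such points with $\delta>\ell/\sqrt N$ tends to zero. The others have $\theta^2\le C\ell/\sqrt N$, so Theorem \ref{main} applies to them, with $\Re\zeta=\sqrt{\varrho_N}\,\delta\,(1+O(N^{-1/5}))$. For fixed $(\mathsf x,\mathsf y)$,
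\[ 2(\Re\zeta)^2=\frac{m_N}2+\mathsf x+\frac{\mathsf y^2}2+o(1),\qquad\Psi(2\Re\zeta)\sim\frac1{\pi\sqrt{2\pi m_N}}. \]
In the coordinates $(\mathsf x,\mathsf y)$, the one-point function is therefore asymptotic to
\[ \frac{(\varrho_N/\mathfrak c^2)^{1/4}e^{-m_N/2}}{2^{3/2}\pi\,m_N^{5/4}}\cdot\frac{e^{-\mathsf x-\mathsf y^2/2}}{\sqrt{2\pi}}. \]
The first factor tends to $1$ by the choice of $m_N$.

For fixed points with distinct $\mathsf y_i$, we have $|\zeta_i+\bar\zeta_j|\ge N^{1/5}$ when $i\ne j$ and $N$ is large. Integration by parts gives $|\Psi(z)|\le C/|z|$ for $\Re z\ge0$. The diagonal entries $\Psi(2\Re\zeta_j)$ are at least $c/\ell$. So the off-diagonal entries and the error $O(N^{-1/6})$ are both negligible. Hence the rescaled $k$-point function converges almost everywhere to the product of the limiting intensities.

Throughout the region considered, $2(\Re\zeta)^2\ge m_N/2+\mathsf x+c\mathsf y^2-C$. By Hadamard's inequality, the rescaled $k$-point function is then at most $C\prod_je^{-\mathsf x_j-c\mathsf y_j^2}$. By dominated convergence, all joint factorial moments of the counts in disjoint Borel subsets of $\{\mathsf x>\mathsf x_*\}$ converge to those of the Poisson process. This includes the total count, which gives the Gumbel law.
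\end{proof}

\section{Study of the critical point}\label{s.crit}

In this section $\sigma=4$, and the curves $\Gamma^\pm$ meet at $\ii\pi$. The determinant in \eqref{e.exact} no longer splits, but it has a scaling limit as a whole. At this scale, the Gaussian smoothing becomes a Laplace transform.

\subsection{Characterization of the limit}

Let $\mathcal C^+$ run from $\infty e^{-\ii\pi/4}$ to $\infty e^{\ii\pi/4}$, and let $\mathcal C^-$ be its mirror image in $\ii\R$. Define
\[ \mathcal F^\pm(\zeta,y)=\int_{\mathcal C^\pm}(\zeta^2+\zeta\tau+\tau^2)\,e^{(\tau^4-\zeta^4)/4-\ii y\tau}\,\frac{d\tau}{\ii\sqrt{2\pi}}. \]
For $y\in\R^k$ with distinct entries, let $\mathcal D_\infty(\omega)$ be the $2k\times2k$ determinant with entries $\big(\prod_{l\ne j}(\partial+\ii y_l)\mathcal F^\pm(\cdot,y_j)\big)(\omega_i)$. For $\zeta\in\C^k$, put
\[ \mathcal W_k(y;\zeta)=\prod_{i<j}(y_i-y_j)^{-2}\int_{\R_+^{k\times k}}\mathcal D_\infty\Big(\big(\zeta_i+\textstyle\sum_j\nu_{ij}\big)_{i\le k},\ \big(-\bar\zeta_j-\sum_i\nu_{ij}\big)_{j\le k}\Big)\,d\nu. \]

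\begin{theorem}\label{t.crit.full}
For each $\zeta\in\C^k$, there is a unique finite measure $\mathcal M_k(dv;\zeta)$ on $\R^k$ such that
\[ \int e^{2v\cdot y}\,\mathcal M_k(dv;\zeta)=(2\pi)^{-k}|\mathcal W_k(y;\zeta)| \]
for all $y$ with distinct entries. The $k$-th correlation measure in Theorem \ref{t.crit} converges vaguely to $\mathcal M_k(dv;\xi+\ii v)\,d\xi$.
\end{theorem}

The last expression means the limit of $\sum_n\chi_n(v)\,\mathcal M_k(dv;\xi+\ii v_n)\,d\xi$ along partitions of unity $(\chi_n)$ of vanishing mesh, with $v_n$ in the support of $\chi_n$. The existence of this limit is part of the theorem.

Put $\eta=(48/N)^{1/4}$, $\eta'=s\eta/2=s(3/N)^{1/4}$, $h_N=\eps/\eta$ and $\gg(w)=e^{N(w-\ii\pi)^2/4s}$.

\begin{lemma}\label{l.crit}
Let $w=\ii\pi+\eta'\zeta$. Uniformly for bounded $\Im\zeta$ and bounded real $y$,
\[ \sqrt{\frac{s\eta^2}{2\eps}}\;\frac{F^\pm(w,\ii\pi+\ii h_Ny)}{\gg(w)}=\mathcal F^\pm(\zeta,y)+o(1)\,e^{-|\Re\zeta|}. \]
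\end{lemma}

\begin{proof}
Let $Q(x)=\cosh(x/2)^Ne^{-x^2/2\eps}$. Then $R(\ii\pi+x,\ii\pi+x')=e^{(x^2-x'^2)/2\eps}\tilde R(x,x')$, where
\[ \tilde R(x,x')=\frac1{\sh(x-x')}\Big(\frac{Q(x-\eps/2)}{Q(x'-\eps/2)}-\frac{Q(x+\eps/2)}{Q(x'+\eps/2)}\Big). \]
Put $\Xi'=\sqrt{2/s}\,\Xi$. Completing the square in the Gaussian integral for $\HH_u$ shows that the left side of the lemma equals
\[ e^{-h_N^2y^2/2\eps}\;\E\int_{(\Gamma^\pm-\ii\pi)/\eta}\frac{\eta^2}\eps\,\tilde R(\eta\zeta+\Xi',\eta\tau)\,e^{-\ii y\tau}\,\frac{d\tau}{\ii\sqrt{2\pi}}. \]
The prefactor tends to $1$. Near zero, $\log Q(x)=-Nx^4/192+O(N|x|^6)$. Hence, for $|\zeta|,|\tau|\le\ell$ and $|\Xi'|\le\ell^2/\sqrt N$,
\[ \frac{\eta^2}\eps\tilde R(\eta\zeta+\Xi',\eta\tau)=\big(\zeta^2+\zeta\tau+\tau^2+O(N^{-1/5})\big)e^{(\tau^4-\zeta^4)/4}. \]
The expansion $T(\ii\pi+x+\ii v)=4+x^2/3-v^2+\cdots$ shows that $\Gamma^+$ leaves $\ii\pi$ at the angles $\pm\pi/6$. In these directions $e^{\tau^4/4}$ decays, and the contour can be deformed to $\mathcal C^+$. The same holds for $\Gamma^-$. This produces $\mathcal F^\pm$ with the stated error.

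Outside the region just treated, we use \eqref{e.R} and three bounds:
\begin{align*}
|Q(x')|^{-1}&\le\exp\big(-cN\min(|x'|^4,|x'|^2)\big)&&\text{for }x'\in\Gamma^\pm-\ii\pi,\\
|Q(x)|&\le\exp\big(N(\Im x)^2/4-cN\min(|x|^4,|x|^2)\big)&&\text{for }x\in\C,\\
|Q(x)|&\le C_M\exp\big(-c(\Re x/\eta)^2\big)&&\text{for }|\Im x|\le M\eta.
\end{align*}
The first follows from the Taylor expansion and Lemma \ref{l.curve}(3). The second is Lemma \ref{l.tangent} at $\ii\pi$. The third follows from the Taylor expansion for small $x$, and from the second bound otherwise.

If $u\ge0$, then $\Xi'$ is real and the third bound applies. If $u<0$, it applies when $|\Xi'|\le M'\eta$. For $|\Xi'|>M'\eta$ with $M'$ large, we use the second bound. The density of $\Xi'$ is proportional to $e^{-Ns|\Xi'|^2/4|u|}$, and $s>|u|$, so this event gains a factor $e^{-c\sqrt N}$. Altogether, the remainder is at most $N^Ce^{-c\ell^2}e^{-|\Re\zeta|}$.
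\end{proof}

\begin{proof}[Proof of Theorem \ref{t.crit.full}]
We have $S^n(\gg F)(w)=e^{\ii\pi n}\gg(w)F(w-2sn/N)$. After division by $\gg$, the operator $S^n$ is thus a translation of $\zeta$ by $-nh_N$, up to a phase that cancels in \eqref{e.exact}. In particular, $h_N^{-1}\sh(\aa-\ii\pi-\ii h_Ny)$ becomes a difference quotient for $-(\partial+\ii y)$, and $h_NL_{ij}$ becomes a Riemann sum for the integral in $\nu_{ij}$.

By Cauchy's estimate, Lemma \ref{l.crit} remains true after taking difference quotients. Its weight $e^{-|\Re\zeta|}$ dominates the Riemann sums. The powers of $h_N$ in \eqref{e.exact} combine to $h_N^{2k(k-1)-k^2-k(k-1)}=h_N^{-k}$. With $w_j=\ii\pi+\eta'\zeta_j$, and for $y$ with distinct entries, we obtain
\begin{equation}\label{e.critlim}
\eta'^{\,k}\,G_0(\pi+h_Ny;w)\prod_j|\gg(w_j)|^{-2}\longrightarrow(2\pi)^{-k}|\mathcal W_k(y;\zeta)|,
\end{equation}
locally uniformly in $\zeta$.

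Define the nonnegative function
\[ \mathsf m_N(v;\zeta)=\eta'^{\,2k}\prod_j\mathsf n(\eta'v_j)\,|\gg(w_j)|^{-2}\cdot G_s(\pi+\eta'v;w). \]
By \eqref{e.rhoG}, the rescaled correlation function at $\xi+\ii v$ is $\mathsf m_N(v;\xi+\ii v)$. Recall that $G_0$ is the Gaussian convolution of $G_s$, and note that $N\eta'h_N/s=2$. Hence $\int e^{2v\cdot y}\mathsf m_N(v;\zeta)\,dv$ equals the left side of \eqref{e.critlim} multiplied by $e^{Nh_N^2|y|^2/2s}$, a factor that tends to $1$. By the continuity theorem for Laplace transforms, $\mathsf m_N(v;\zeta)\,dv$ converges weakly to a measure $\mathcal M_k(dv;\zeta)$ as claimed. By convexity in $y$, the total masses are bounded locally uniformly in $\zeta$.

It remains to restrict to $\Im\zeta=v$. For fixed $v$, the function $\mathsf m_N(v;\cdot)$ is a positive mixture of squared moduli of holomorphic functions of $\zeta$. Let $\zeta,\zeta'$ lie in a ball, and let $\mathcal B$ be a larger concentric ball. The mean value inequality gives
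\[ |\mathsf m_N(v;\zeta)-\mathsf m_N(v;\zeta')|\le C|\zeta-\zeta'|\int_{\mathcal B}\mathsf m_N(v;\zeta'')\,d\zeta''. \]
So, on compact sets, replacing $\mathsf m_N(v;\xi+\ii v)$ by $\sum_n\chi_n(v)\mathsf m_N(v;\xi+\ii v_n)$ causes an $L^1$ error of the order of the mesh, uniformly in $N$. Let $N\to\infty$, and then let the mesh tend to zero.
\end{proof}

\subsection{The one-point function}

We finish the proof of Theorem \ref{t.crit} by computing $\mathcal M_1$. Put $e_1=\tau+\tau'$ and $e_2=\tau\tau'$, and define
\[ \langle F\rangle=\int_{\mathcal C^+}\frac{d\tau}\ii\int_{\mathcal C^-}\frac{d\tau'}\ii\,(\tau-\tau')\,e^{(\tau^4+\tau'^4)/4}F. \]
With $\omega=\zeta+\nu$ and $\omega'=-\bar\omega$, expanding the $2\times2$ determinant gives
\[ \mathcal W_1(y;\zeta)=-\frac1{2\pi}\int_0^\infty(\omega-\omega')\,e^{-(\omega^4+\omega'^4)/4}\,\Big\langle\big(\omega\omega'+(\omega+\omega')e_1+e_2\big)e^{-\ii ye_1}\Big\rangle\,d\nu. \]
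Integration by parts along $\partial_\tau-\partial_{\tau'}$ and $\partial_\tau+\partial_{\tau'}$ gives
\[ \langle e_2F(e_1)\rangle=\langle e_1^2F(e_1)\rangle,\qquad\langle F'(e_1)\rangle=\langle e_1^3F(e_1)\rangle. \]
Gamma integrals give $\langle1\rangle=\sqrt\pi\,\Gamma(\frac14)$, $\langle e_1\rangle=0$ and $\langle e_1^2\rangle=-2\sqrt\pi\,\Gamma(\frac34)$. The functional $F\mapsto2\sqrt{2\pi}\int_\R F(2\ii v)e^{-4v^4}dv$ satisfies the same recursion and has the same three initial values. Hence it equals $\langle F(e_1)\rangle$ on polynomials, and by power series expansion also on polynomials times exponentials.

It follows that $\mathcal M_1(dv;\xi+\ii v_0)$ has the continuous density
\[ \frac{e^{-4v^4}}{\pi\sqrt{2\pi}}\int_\xi^\infty2x\,\big(x^2+(v_0+2v)^2\big)\,e^{-(x^4-6x^2v_0^2+v_0^4)/2}\,dx. \]
This is nonnegative because the integrand is odd in $x$. Set $v_0=v$ and substitute $t=x^2-3v^2$. The result is
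\[ \frac1{\pi\sqrt{2\pi}}\int_{\xi^2-3v^2}^\infty(12v^2+t)\,e^{-t^2/2}\,dt, \]
which is \eqref{e.critdens}. \hfill$\square$

\appendix
\section{Appendix. The Joint Eigenvalue Density}\label{app}

We prove Proposition \ref{p.density}, using the Iwasawa decomposition as in \cite{NRW}. Write $B(t)=\mathsf n_te^{x(t)}\mathsf k_t$, where $\mathsf n_t$ is unipotent upper triangular, $x(t)$ is real diagonal and $\mathsf k_t\in\U_N$. The increments of $B$ are independent, and their law is invariant under unitary conjugation. Hence $(x,\mathsf k)$ is a continuous L\'evy process on $\R^N\times\U_N$. By Hunt's theorem \cite{Liao}, it is determined by a covariance and a constant drift.

The covariance is found by linearizing at the identity. Split $H_2=H_++H_0+H_-$ into its upper, diagonal and lower parts. Then
\[ W=2\sqrt s\,H_++\sqrt s\,H_0+\big(\ii\sqrt r\,H_1+\sqrt s\,(H_--H_+)\big). \]
The last term is skew-Hermitian and independent of $H_0$. The drift of $\mathsf k$ vanishes: it is diagonal by invariance under conjugation by diagonal unitaries, and real by invariance under complex conjugation.

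Thus $x(1)$ is Gaussian with covariance $(s/N)I$, and it is independent of $\mathsf k$. The generator of $\mathsf k$ is $\frac12(\sigma\Delta-s\Delta_{\mathrm{diag}})$, where $\Delta$ is the Laplacian of $\U_N$ and $\Delta_{\mathrm{diag}}$ is its part along the diagonal directions. On the weight space $m$ of the representation $\Lambda$, this generator acts by $-\sigma c_\Lambda/2+s|m|^2/2N$. By the Peter--Weyl theorem, the density of $\mathsf k_1$ at $\mathrm{diag}(e^{\ii\theta})$ is $q_s(\theta)$. Varying $s$ with $\sigma$ fixed shows that $q_v\ge0$ for all $0\le v<\sigma$.

Let $\phi$ be the Lebesgue density of $B$, and let $\mathsf T$ range over the strictly upper triangular matrices. The Jacobian of the Iwasawa coordinates is the exponential of a linear function of $x$. Hence, for some $\beta\in\R^N$,
\[ \int\phi(\mathrm{diag}(e^w)+\mathsf T)\,d\mathsf T=\mathrm{const}\cdot e^{\beta\cdot x}\,q_s(\theta)\prod_j\mathsf n(x_j). \]
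The restriction to diagonal $\mathsf k$ is justified by continuity, which follows from the Gaussian upper bound for heat kernels on Lie groups \cite{VSC}.

The law of $B$ is invariant under unitary conjugation. By the Jacobian of the Schur decomposition \cite{HKPV}, the symmetric density of the $z_j$ is therefore a constant times the left side times $\prod_{i<j}|z_i-z_j|^2$. In the variables $w$, this is the asserted density up to a constant and a factor $e^{\beta'\cdot x}$. Symmetry forces all entries of $\beta'$ to be equal. The remaining factors are even in $x$, while $\sum_jx_j=\log|\det B|=\sqrt s\,\mathrm{Tr}\,H_2(1)$ has mean zero. So $\beta'=0$.

Finally, expand $|A|^2$ into exponentials, as in the proof of Proposition \ref{p.exact}. This gives
\[ \int|A(w)|^2q_s(\theta)\prod_j\mathsf n(x_j)\,dw=e^{2s|\varpi|^2/N}\int|A(\ii\theta)|^2p(\theta)\,d\theta=e^{2s|\varpi|^2/N}N!\,(2\pi)^N \]
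by Weyl's integration formula, which fixes the constant. \hfill$\square$

\end{document}
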